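\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\bF}{\mathbf F}\newcommand{\bK}{\mathbf K}\newcommand{\bE}{\mathbf E}
\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill$\square$\medskip}
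\begin{document}

\noindent{\small Algebraic Geometry / Number Theory\\
G\'eom\'etrie alg\'ebrique / Th\'eorie des nombres}

\begin{center}\large\bf Rational points over all extensions of bounded degree:\\
a bound independent of the ground field\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\noindent{\bf Abstract.} We show that the weak form of Lang's conjecture gives a
number $N(g,d)$, the same for every number field $K$, such that a curve of genus
$g>1$ over an extension of $K$ of degree at most $d$ has at most $N(g,d)$ rational
points, apart from finitely many geometric isomorphism classes of curves. The
geometric ingredient is unconditional: for large $n$, all subvarieties of a natural
open subset of $\Sym^d M_{g,n}$ are of general type.

\begin{center}\normalsize\bf Points rationnels sur les extensions de degr\'e
born\'e:\\ une borne ind\'ependante du corps de base\end{center}

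\noindent{\bf R\'esum\'e.} Sous la seule conjecture faible de Lang, une courbe de
genre $g>1$ sur une extension de degr\'e $\le d$ d'un corps de nombres $K$ a au plus
$N(g,d)$ points rationnels, \`a un nombre fini de classes g\'eom\'etriques pr\`es.
L'entier $N(g,d)$ ne d\'epend pas de $K$.}

\bigskip

Let $K$ be a number field. By {\em Lang's conjecture over $K$} we mean its weak form
\cite{lang}: on a $K$-variety of general type and of positive dimension, the
$K$-points are not Zariski dense. Caporaso, Harris and Mazur \cite{chm} deduced from
it a bound for the number of $K$-points on curves of genus $g>1$. Abramovich
\cite{abr} obtained a single bound for all extensions of $K$ of degree $\le3$, and
Pacelli \cite{pac} for all extensions of degree $\le d$ (see also \cite{av}). These
bounds depend on $K$. A bound independent of $K$, with finitely many exceptional
curves for each $K$, is obtained in \cite{chm,chm2} for $d=1$ from the {\em strong}
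Lang conjecture, which requires one exceptional subvariety to serve for all number
fields. Pacelli asks what that conjecture would give in degree $d$. The
unconditional bounds of \cite{dgh,kuh} involve the Mordell--Weil rank.

We obtain independence of $K$ in every degree, without the strong conjecture. Write
$[C,P]\in M_{g,1}(\overline K)$ for the moduli point of a pointed curve.

\begin{thm}
For $g>1$ and $d\ge1$ there is an integer $N(g,d)$ with the following property. Let
$K$ be a number field, or any field of characteristic $0$, over which Lang's
conjecture holds. Then there is a finite set $\Sigma\subset M_{g,1}(\overline K)$
such that, for every extension $L/K$ of degree $\le d$ and every smooth projective
geometrically connected curve $C$ of genus $g$ over $L$,
$$\#\{P\in C(L):\ [C,P]\notin\Sigma\}\le N(g,d).$$
\end{thm}

For $n>2g+2$, let $X_{n,d}\subset\Sym^dM_{g,n}$ be the open set of cycles
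$\sum_{j=1}^d[C^j,P^j_1,\dots,P^j_n]$ such that, for each $i$, the $d$ points
$[C^j,P^j_i]$ of $M_{g,1}$ are distinct. Thus $X_{n,1}=M_{g,n}$. Theorem 1 comes
from the following statement, which uses no conjecture.

\begin{thm}
In characteristic $0$, if $n$ is large enough in terms of $g$ and $d$, every
subvariety of $X_{n,d}$ of positive dimension is of general type.
\end{thm}

\head{Remarks.} A curve has at most $84(g-1)\#\Sigma$ points with
$[C,P]\in\Sigma$, so Theorem 1 contains the uniform bounds of \cite{abr} and
\cite{pac}. Outside finitely many $\overline K$-isomorphism classes it gives
$\#C(L)\le N(g,d)$, for all $L$ at once. The dependence on $d$ is necessary, as one
sees from the curves $y^2=f(x)$ over the fields $K(\sqrt{f(1)},\dots,\sqrt{f(j)})$.
For rational curves and $d\le2$, a statement of the kind of Theorem 2 is deduced
from Lang's conjecture for function fields in \cite{av}.

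The fibered power theorems used in \cite{chm,abr,pac} need a number of factors that
depends on the subvariety, so we argue differently. On a limit of counterexamples,
jet differentials show that the marked points satisfy a system of differential
equations of finite order. This produces a very positive line bundle for which the
points have very small height. Reduction modulo a large prime then gives a
contradiction.

We use Siu's inequality several times \cite[2.2.15]{laz}: if $A,A'$ are nef classes
on a projective variety of dimension $m$ and $A^m>mA^{m-1}A'$, then $A-A'$ is big.

\head{Preliminaries on heights.} Let $k$ be algebraically closed of characteristic
$0$. A {\em base} is a normal projective $k$-variety $Z$ of positive dimension,
either $\PP^1$ or not uniruled, with an ample class $H$. We write $\deg$ for a fixed
positive rational multiple of the degree with respect to $H^{\dim Z-1}$. On a finite
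cover of $Z$, degrees are divided by the degree of the cover.

We freely remove closed sets of codimension $\ge2$ from $Z$, so that $Z$ is smooth
and rational maps from $Z$ to projective varieties are morphisms. Degrees can be
computed on a general complete intersection curve $B\subset Z$ of high degree. On a
variety fibered over $B$, we denote by $\Phi$ the pullback of the class of degree
$1$. Put $\delta=\max(\deg K_Z,0)$. If $Z$ is not uniruled, $\Omega_Z|_B$ is nef
\cite{miy}. So in all cases the maximal slopes satisfy
\begin{equation}\label{taut}
\mu_{\max}(\Omega_Z^{\otimes j}|_B)\le j\delta .
\end{equation}

Let $F=k(Z)$, let $[F':F]\le d$, and let $C/F'$ be a curve of genus $g$. Let $\omega$
be the dualizing sheaf of its stable model over a cover of $B$. For $P\in C(F')$ put
$\psi(P)=\omega\cdot P$ and $h(P)=\omega^2+\psi(P)$. Then $h(P)$ is the height of
$[C,P]$ for an ample class on $\overline M_{g,1}$ \cite{cor}. Call $P$ {\em rigid}
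if $(C,P)$ has no nontrivial geometric automorphism. At most $84(g-1)(2g+2)$ points
are not rigid.

\begin{lem}
{\rm(a)} We have $\psi(P)\ge h(P)/(2g-1)^2$.

{\rm(b)} If $P_0$ is rigid and $F'=F([C,P_0])$, then $h(P)\le c_1(h(P_0)+\delta)$
for all $P\in C(F')$, where $c_1$ depends only on $g$ and $d$.
\end{lem}
\pf The Hodge index theorem on the regular semistable model gives
$(\omega-(2g-2)P)^2\le0$. That is, $\omega^2\le4g(g-1)\psi(P)$, which is (a).

Fix a projective embedding of $\overline M_{g,1}$. Some ratio of linear forms,
evaluated at $[C,P_0]$, generates $F'/F$. Some form of bounded degree vanishes
outside the fine moduli space of rigid smooth pointed curves, and does not vanish at
$[C,P_0]$. The poles and the discriminant of the first, with the zeros of the
second, give a reduced divisor $\Delta\subset Z$ of degree $O(h(P_0))$. Outside
$\Delta$ the extension $F'/F$ is unramified and $C$ has good reduction.

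Pass to a cover unramified outside $\Delta$ over which $(C,P)$ has stable reduction,
and let $\pi:\mathcal X\to\widetilde B$ be the stable pointed model. We may assume
$h(P)>0$, and we follow the method of \cite{ev}. The class
$A=\omega_{\mathcal X/\widetilde B}(P)$ is nef, with $A^2=h(P)$ and $A\Phi=2g-1$.
For rational $t<h(P)/(4g-2)$ we can therefore write $A\equiv t\Phi+A'$ with $A'$
effective. For rational $0<\eta<1/(2g-1)$, the class
$A-\eta t\Phi\equiv(1-\eta)A+\eta A'$ is the sum of a nef and big class and an
effective divisor with coefficients $<1$ on the general fiber. By the
Kawamata--Viehweg semipositivity theorem, all slopes of
$\pi_*(\omega_{\mathcal X/\widetilde B}\otimes A)$ are $\ge\eta t$.

This bundle is the pullback of the logarithmic cotangent bundle of the stack
$\overline{\mathcal M}_{g,1}$. It maps nontrivially to the pullback of
$\Omega_Z(\log\Delta)$, whose slopes are $\le\delta+\deg\Delta$. This proves (b).
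\qed

\head{Preliminaries on jets.} Assume that $k$ has infinite transcendence degree over
$\QQ$. Let $W$ be a smooth projective $k$-variety whose function field $E$ is
contained in a field $\Lambda$, and let $D$ be a $k$-derivation of $\Lambda$. Let
$\cJ\subset\Lambda$ be the sheaf of $\cO_W$-algebras generated by all derivatives of
local functions, and $\overline\cJ$ its integral closure.

\head{Terminology:} Let $\cG$ be a quotient of $\Omega_{E/k}\otimes_E\Lambda$ of
dimension $e$. A divisor $M$ on $W$ is {\em carried by $\cG$ in degree $b$} if
$\cO(M)$ embeds in the image of
$(\wedge^e\Omega_W)^{\otimes b}\to(\wedge^e\cG)^{\otimes b}$.

\medskip
The next result is a form of Demailly's existence theorem for jet differentials on
directed varieties \cite{dem}. As in his proof, the gain comes from the divergence of
the harmonic series. See \cite{cad} for an algebraic proof in the smooth case. We
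give a direct argument, since our $\cG$ may be singular and may depend on higher
derivatives.

\begin{prp}
Let $e>0$ be the differential transcendence degree over $k$ of the differential
field generated by $E$. There is a quotient $\cG$ of dimension $e$, depending only
on $E\subset\Lambda$ and $D$, with the following property. If $M$ is carried by
$\cG$, $A$ is ample and $\eps>0$, then
$H^0(W,\overline\cJ(u'A-uM))\ne0$ for some integers $u>0$ and $0\le u'\le\eps u$.
\end{prp}
\pf Let $E^{(j)}$ be generated by the derivatives of order $\le j$ of the elements
of $E$. The surjections
$\Omega_{E/k}\otimes\Lambda\to\Omega_{E^{(j)}/E^{(j-1)}}\otimes\Lambda$,
$dz\mapsto d(D^jz)$, have increasing kernels. So for $j\ge j_0$ they all define the
same quotient $\cG$, of dimension $e$. Choose $x_1,\dots,x_e\in E$ whose
differentials form a basis of $\cG$. Put $E'=E^{(j_0)}$ and $y_{ij}=D^{j_0+j}x_i$
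for $j\ge1$. The $y_{ij}$ are algebraically independent over $E'$, and on $E'$ we
have $D=D_0+\sum y_{i1}D_i$ for some derivations $D_0,\dots,D_e$ of $E'$. For
$z\in E$, the elements $D_iD^{j_0}z$ are the coordinates of $dz$ in $\cG$.

The embedding of $\cO(M)$ is multiplication by
$\theta\,(dx_1\wedge\dots\wedge dx_e)^b$ with $0\neq\theta\in E'$. Replace $A$ by a
very ample effective divisor equivalent to a large multiple of it. We can then assume
that the $dx_i$ lie in $H^0(\Omega_W(A))$, and that $H^0(\cJ(A))$ contains a
transcendence basis $g_1,\dots,g_p$ of $E'/k$. All these data are defined over an
algebraically closed subfield $k_0\subset k$ of finite transcendence degree. Take
$\Gamma\in|A|$ generic over $k_0$, and put $W^\circ=W\setminus\Gamma$.

Let $\cJ_j\subset\cJ$ be generated by the derivatives of order $\le j$, and let $Y_j$
be the normalization of its relative spectrum. Let $v$ run over the finitely many
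prime divisors of $Y_{j_0}$ above $\Gamma$. Since $\Gamma$ contains no
$k_0$-subvariety, each prime divisor of $Y_{j_0+J}$ above $\Gamma$ meets the open set
on which $Y_{j_0+J}$ agrees with $Y_{j_0}\times\mathbb A^{eJ}$. By normality, it is
enough to find a nonzero polynomial $Q\in E'[y]$ in
$H^0(W^\circ,\cJ(u'A-uM))$ whose coefficients satisfy $v\ge0$ for all $v$.

{\em Building blocks.} Give $y_{ij}$ the weight $2j-1$. On the affine set $W^\circ$,
express $\theta\,(dx_1\wedge\dots\wedge dx_e)^b$ and the $dx_i$ in terms of
differentials $dz$ of regular functions. Replace differentials by derivatives
$D^{j_0+j}z$, and wedge products by determinants. We obtain:
\begin{itemize}
\item for any $b$ sequences $j_1<\dots<j_e$, a section of $\cJ(-M)$ on $W^\circ$
whose part of top weight is $\theta$ times the product of the $b$ determinants
$\det(y_{ij_a})_{i,a}$;
\item for any $i,j$, a section of $\cJ(A)$ on $W^\circ$ whose part of top weight is
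$y_{ij}$.
\end{itemize}
Fix a finitely generated $k$-algebra in $E'$, stable under $D_0,\dots,D_e$, which
contains the $g_i$, the $D^{j_0}z$ and the finitely many coefficients used above.
Filter it by the degree in a set of generators. Each application of $D$ either
shifts a variable, raising the weight by $2$, or differentiates a coefficient,
raising the weight by at most $1$. Hence, in a block, a monomial whose weight is $w$
less than the top weight has a coefficient of degree $O(1+w)$, with $v\ge-O(w)$.
(For $w=0$, note that $v(\theta)=0$.) The constants do not depend on the orders $j$.

{\em Many sections.} Choose successively large integers $\beta$, $J$ and $m$. Let
$\mathcal M$ be the set of monomials $\mu=\prod_{j\le J}y_{ij}^{\mu_{ij}}$ of weight
$\le m$, and let $w_\mu$ be $m$ minus the weight of $\mu$. Put $s=m/(eJ+1)$ and
$u_0=\frac12s\log J$. As $m\to\infty$, the vector formed by the
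$(2j-1)\mu_{ij}/s$ and $w_\mu/s$ becomes uniformly distributed on a simplex. In the
limit its coordinates have mean $1$, have $l$-th moment $\le l!$, and are negatively
correlated.

Cut $[1,J]$ into $\beta$ intervals at the points $J^{l/\beta}$. For fixed $i$, the
sum of the $\mu_{ij}/s$ over one interval has mean $(\log J)/2\beta+O(1)$ and bounded
variance. By Chebyshev's inequality, for at least half of the $\mu\in\mathcal M$, all
these $e\beta$ sums of exponents $\mu_{ij}$ lie between $(1\pm1/\beta)u_0/\beta$.

From such a $\mu$ extract chains $y_{1j_1}\cdots y_{ej_e}$, taking $j_i$ in the
interval numbered $l+i-1$, for $l=1,\dots,\beta-e+1$. We can extract $bu$ chains,
where $u=\lfloor(1-(e+1)/\beta)u_0/b\rfloor$, and then $O(u/\beta)$ variables remain.
A chain is the lexicographically leading monomial of the corresponding determinant.
So a product of blocks has leading term $\theta^u\mu$, for the order given first by
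weight and then lexicographically. Multiply these products by the monomials of degree
$\le u/\beta$ in the $g_i$. We get at least
$\frac12\#\mathcal M\,(u/\beta)^p/p!$ independent sections of $\cJ(u'A-uM)$ on
$W^\circ$, with $u'=O(u/\beta)\le\eps u$.

{\em Few conditions.} In any linear combination of these sections, the coefficient of
$\mu\in\mathcal M$ has degree $O(u+w_\mu)$ and satisfies $v\ge-O(w_\mu)$. Lowering
its order of pole by one is the vanishing of a section on a fixed projective variety
of dimension $p-1$. This costs $O((u+w_\mu)^{p-1})$ linear conditions. So the total
number of conditions is
$$O\Big(\sum_\mu w_\mu(u+w_\mu)^{p-1}\Big)=O(\#\mathcal M\,s\,u^{p-1}),$$
with a constant independent of $J$. Since $u/s$ grows like $\log J$, a nonzero
solution $Q$ exists. \qed

\head{Preliminaries in characteristic $\ell$.} Let $X$ be the reduction of a smooth
scheme over the Witt vectors of length $2$ of a finite field of characteristic
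$\ell$. The affine functions on the torsor of local liftings of Frobenius form an
extension
$$0\to\cO_X\cdot\mathbf 1\to\cE_X\to\Fr^*\Omega_X\to0$$
of bundles with integrable connection, functorial for lifted morphisms
\cite{di,ov}. A lifted function $z$ gives the section
$w(z):\phi\mapsto(\phi^*z-z^\ell)/\ell$ above $\Fr^*dz$, and
\begin{equation}\label{conn}
\nabla\mathbf 1=0,\qquad\nabla w(z)=-z^{\ell-1}dz\otimes\mathbf 1 .
\end{equation}
We use $\cE_X$ as a substitute for a Miyaoka--Yau inequality, in the spirit of
\cite{lgr}.

We also need the containment $I^{(mj)}\subset I^j$ for the ideal $I$ of a finite set
of rational points of $\PP^m$, valid over any field \cite{hh}. It implies:
\begin{itemize}
\item[($*$)] if the set lies on no hypersurface of degree $<a$, then a hypersurface
with multiplicity $\ge j$ at each of its points has degree $\ge a\lfloor j/m\rfloor$.
\end{itemize}

\head{Proof of the theorems.} Both theorems will follow from one height inequality.

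\begin{prp}
There are constants $n_0$ and $c$, depending only on $g$ and $d$, with the following
property. Let $Z$ be a base, $[F':F]\le d$, and $C/F'$ a curve of genus $g$. Let
$S\subset C(F')$ be a finite set of at least $n_0$ points, with $F'=F([C,P])$ for all
$P\in S$. Then $h(P)\le c\,\delta$ for all $P\in S$.
\end{prp}

Suppose that this is false. After rescaling the degrees, we get a sequence
$(Z_\nu,F'_\nu,C_\nu,S_\nu)$ with $\#S_\nu\to\infty$, $\max_{S_\nu}h=1$ and
$\delta_\nu\to0$. Remove the points that are not rigid. By Lemma 1 there is $c_2>0$
such that, for large $\nu$,
\begin{equation}\label{ht}
c_2\le\psi(P)\le h(P)\le1\qquad(P\in S_\nu).
\end{equation}
We may take $k$ countable and of infinite transcendence degree. Lemmas 2 to 9 will
lead to a contradiction.

\head{Notation:} Fix a nonprincipal ultrafilter; limits and bounds refer to it. Let
$\bF,\bF',C,S$ be the ultraproducts of the $F_\nu,F'_\nu,C_\nu,S_\nu$. The set $S$ is
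uncountable. Let $\bK\subset\bF$ be the field of elements whose polar divisors have
bounded degree. It is algebraically closed in $\bF$. For a projective $k$-variety
$W$, a divisor $M$ on $W$ and $q\in W(\bK)$, put $h_M(q)=\lim\deg q_\nu^*M$. We often
omit the index $\nu$.

By (\ref{ht}), the points $[C,P]$ are algebraic over $\bK$. For $n>2g+2$ the moduli
space $M_{g,n}$ is fine and quasi-finite over $M_{g,1}^n$. Hence
$\bF'=\bK'\otimes_\bK\bF$ for a finite extension $\bK'/\bK$, over which $C$ and all
points of $S$ are defined. Thus $S\subset V(\bK)$, where $V$ is the Weil restriction
of $C$ from $\bK'$ to $\bK$.

Let $\widetilde\bK\supset\bK'$ be a Galois extension of $\bK$, of finite degree $b$,
over which the conjugates $C^\sigma$ have level $3$ structures. Let $E_0\subset\bK$ be
a finitely generated extension of $k$ to which $\bK'$, $\widetilde\bK$, $C$ and the
level structures descend.

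Finally, let $\Lambda_\nu$ be the function field of the space of arcs of $Z_\nu$. It
is obtained from $F_\nu$ by adjoining independent variables $D^jz$, $j\ge1$, for $z$
in a transcendence basis. Let $(\Lambda,D)$ be the ultraproduct. The field $\bK$ is
algebraically closed in $\Lambda$.

\begin{lem}
There is a constant $c_3$, depending on $E_0$, with the following property. Let
$P_1,\dots,P_r\in S$ and $E=E_0(P_1,\dots,P_r)$. Let $\cG$ be a quotient of
$\Omega_{E/k}\otimes\Lambda$ of dimension $e$. Then some smooth projective model $W$
of $E$ has a divisor $M$, carried by $\cG$ in degree $b$, such that
$h_M(q)\ge b(c_2e-c_3)$ at the tautological point $q\in W(\bK)$.
\end{lem}
\pf Tildes denote the Galois extensions of degree $b$ which induce $\widetilde\bK$,
and the normalizations in them. Choose a smooth projective model $W_0$ of $E_0$ such
that the $C^\sigma$ extend to stable curves $\cC^\sigma$ over $\widetilde W_0$; the
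level structures make this possible \cite[2.24]{dj}. Choose a divisor $\Delta$
outside which $\widetilde W_0\to W_0$ is \'etale and these curves are smooth. Choose
$A_0$ ample with $\Omega_{W_0}(A_0)$ globally generated. Then take
$\phi:W\to W_0$ such that $\phi^{-1}\Delta$ has normal crossings and the
$P_i^\sigma$ are morphisms $\widetilde W\to\cC^\sigma$.

\'Etale locally, the dualizing sheaf $\omega$ of $\cC^\sigma$ is generated by $dz$ at
a smooth point, and by $dz/z$ at a node $zz'=t$, where $t$ is invertible outside
$\Delta$. The pullbacks of these absolute forms to $\widetilde W$ have logarithmic
poles above $\Delta$. So they are sections of the pullback of
$\Omega_W(\log\phi^{-1}\Delta)$.

The images of the lines $(P_i^\sigma)^*\omega$ span
$\Omega_{\widetilde E/\widetilde E_0}$. We can therefore choose $e_0\le\dim W_0$
sections of $\Omega_{W_0}(A_0)$ which give a basis of the image of $\Omega_{E_0/k}$ in
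$\cG$, and $e-e_0$ of these lines which give a basis of the cokernel. Taking wedge
products removes the ambiguity in the absolute forms. So the line bundle
$$\textstyle\bigotimes(P_i^\sigma)^*\omega\otimes\cO(-e_0A_0-\Delta)$$
on $\widetilde W$, the product being over the chosen lines, embeds in the image of
the pullback of $\wedge^e\Omega_W$ in $\wedge^e\cG\otimes_E\widetilde E$. Since
$\Lambda\otimes_E\widetilde E$ is a field, its norm $M$ is carried by $\cG$ in degree
$b$. The estimate follows from (\ref{ht}). \qed

\begin{lem}
The differential subfield of $\Lambda$ generated by $E_0(S)$ has finite differential
transcendence degree over $k$.
\end{lem}
\pf Take $E$ as in Lemma 2, and $e,\cG$ as in Proposition 1. These results give $M$
and a nonzero section $Q$ of $\overline\cJ(u'A-uM)$. On a finite affine cover of $W$,
the section $Q$ satisfies finitely many equations of integral dependence. The jet
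bundles of $Z_\nu$ are smooth, so $Q_\nu$ is a regular jet differential on $Z_\nu$, of
bounded weight, with values in $q_\nu^*(u'A-uM)$. Its leading term gives a nonzero map
$q_\nu^*\cO(uM-u'A)\to\Omega_{Z_\nu}^{\otimes j}$ with $j$ bounded. By (\ref{taut}),
$h_M(q)\le\eps h_A(q)$ for every $\eps>0$. Hence $e\le c_3/c_2$, whatever the points
$P_1,\dots,P_r$. \qed

Elements of $\bF$ with linearly independent differentials are differentially
independent in $\Lambda$. So the differentials of the elements of $E_0(S)$ span an
$\bF$-space with a finite basis $dt_1,\dots,dt_\tau$, where $t_i\in\bK$. Replace $\bK$
by the subfield of those $x$ with $dx$ in this space. Define commuting derivations by
$dx=\sum\partial_ix\,dt_i$.

The form $dt_1\wedge\dots\wedge dt_\tau$ has poles of bounded degree, and hence, by
(\ref{taut}), zeros of bounded degree. By Cramer's rule, one divisor of bounded degree
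bounds the poles of $\partial_ix$ wherever $x$ is regular. Applying this to $x$ and
$1/x$ shows that $\bK$ is stable under the $\partial_i$.

We may shrink $S$, keeping it uncountable, so that it lies in one affine chart of $V$
and one constant bounds the heights of the coordinates $x$ of all its points. Let
$\cA$ be the ring of functions $S\to\bK$ given by polynomials over $\bK$ in the
$\partial^\gamma x$.

\begin{lem}
After replacing $S$ by an uncountable subset, every nonzero element of $\cA$ has at
most countably many zeros, and the domain $\cA$ has finite transcendence degree over
$\bK$.
\end{lem}
\pf By Lemma 3, the coordinates of all the points are $D$-algebraic over one countable
field. So we may assume that they satisfy the same nontrivial differential equations
over $\Lambda$. By the Ritt--Raudenbush theorem, there is a minimal Kolchin closed set
for the $\partial_i$ that contains uncountably many points of $S$. Intersecting $S$
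with it gives the first assertion.

The derivation $D=\sum Dt_i\,\partial_i$ extends to the domain
$\Lambda\otimes_\bK\cA$, and our equations hold there. So the differentials $d(D^jx)$
over $\Lambda$ span a space of some finite dimension $p$. We have
$$\sum_jd(D^jx)\frac{s^j}{j!}=\sum_\gamma d(\partial^\gamma x)\frac{t(s)^\gamma}{\gamma!},
\qquad t_i(s)=\sum_{j\ge1}D^jt_i\frac{s^j}{j!}.$$
The $D^jt_i$ are algebraically independent over $\cA$. So the bound $p$ on the rank of
the coefficients persists when we specialize $t_i(s)$ to $s^{n_i}$. For any finite set
of multi-indices, we can choose the $n_i>0$ so that none of them shares its value
$\sum n_i\gamma_i$ with any other multi-index. Hence the $d(\partial^\gamma x)$ span a
space of dimension $\le p$. \qed

\head{Notation:} Let $V'\subset V$ be the Zariski closure of $S$. It is geometrically
integral of positive dimension. Enlarge $E_0$ so that it contains the $t_i$ and $V'$
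is defined over it. For $r\ge1$ let $\bE$ be the fraction field of $\cA^{\otimes r}$,
let $m$ be its transcendence degree over $\bK$, and put $E=E_0(V'^r)\subset\bE$.

Call a subset of $S^r$ {\em dense} if no nonzero element of $\cA^{\otimes r}$ vanishes
on it. If a dense set is cut into finitely many pieces, one piece is dense. The set $T$
of tuples $P\in S^r$ which are generic points of $V'^r$ over $E_0$ is dense: choose the
entries one at a time, each outside a countable set. We remove from $T$, when needed,
the zeros of a nonzero element of $\cA^{\otimes r}$. The construction of Lemma 2, for
$\cG=\Omega_{E/E_0}\otimes\Lambda$, gives $W\to W_0$ and $M$, which we take the same
for all $P\in T$, and points $q_P\in W(\bK)$.

Let $\cN\subset\Omega_{E/k}\otimes\bE$ be the kernel of
$dz\mapsto\sum\partial_iz\,dt_i$, and let $\cN'$ be its intersection with
$\Omega_{E_0/k}\otimes\bE$. Denote their dimensions by $\rho$ and $\rho'$. Since
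$t_i\in E_0$, we have $\cN/\cN'=\Omega_{E/E_0}\otimes\bE$. Refine $\cN'\subset\cN$ to
a full flag, that is, to an $\bE$-point of the flag bundle $\Fl$ of $\Omega_W$. At
$P\in T$ it specializes to a flag of subbundles of $q_P^*\Omega_W$, in which $\cN_P$ is
the kernel of $q_P^*\Omega_W\to\Omega_Z$.

Let $N_1,N_2,\dots$ be the successive quotients of the universal flag. Choose $M_0$ on
$\Fl$ such that $M_0$ and all $M_i=M_0+N_i$ are very ample. Let $a_i(P)$ be the height,
with respect to $M_i$, of the flag at $P$. These numbers are bounded independently of
$P$, because the flag is given by fixed differential polynomials in the coordinates.
Put $I=\{0\}\cup\{\rho'+1,\dots,\rho\}$.

\begin{lem}
If $r$ is large, then $\sum_{i\in I}(a_i(P)-a_0(P))\ge1$ for all $P\in T$.
\end{lem}
\pf Let $\cB$ be the saturation of the pullback of $\Omega_{W_0}$ in
$q_P^*\Omega_W$. The sum is the limit of
$$\deg(\cN_P/\cN'_P)=\deg(q_P^*\Omega_W/\cB)+\deg(\cB/\cN'_P)-\deg(q_P^*\Omega_W/\cN_P).$$
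In the limit, the first term is at least $h_M(q_P)/b\ge c_2r\dim V'-c_3$. The second is
at least $-\tau h_{A_0}$, which does not depend on $r$. The last degree is at most
$\tau\delta_\nu$ by (\ref{taut}). \qed

Fix such an $r$. For a finite set $U\subset\bE$, let $U_J$ be the set of derivatives of
order $\le J$ of its elements, and write $|U|=\max_{u\in U}|u|$. The next lemma rests
on the abundance of functions on the jet spaces of a curve, which goes back to Grauert
\cite{gra} and Buium \cite{bui}.

\begin{lem}
There are a finite set $U\subset\cA^{\otimes r}$ containing $1$ and an integer $J_0$
such that:

{\rm(a)} one effective divisor $\Theta$ of bounded degree bounds the poles of $u(P)$
for all $u\in U$, $P\in T$;

{\rm(b)} $\bE$ is algebraic over $\bK(U_{J_0})$;

{\rm(c)} for every $R$ there is $J$ such that $|U_{J_0}|^R\le|U_J|$ for every absolute
value on $\bE$ trivial on $\bK$.
\end{lem}
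\pf Fix $\sigma$ and $\partial=\partial_i$. The first jet space of $C^\sigma$ along
$\partial$ is the complement of a section $C_\infty$ in the ruled surface attached to
an extension of $\omega$ by $\cO$. This extension is ample unless it splits
\cite{har}. In either case, for large $j$, the sections of $\cO(jC_\infty)$ restrict
onto $H^0(\omega^j)$. They define a map which is quasi-finite outside the curve given
by the splitting, if there is one. Let $U^{\sigma,i}$ be a basis of these functions,
containing $1$. Evaluate them at each of the $r$ factors. Their span over
$\widetilde\bK$, for all $\sigma$ and $i$, is Galois stable. Let $U$ be a basis of it
defined over $\bK$.

(a) The elements of $U$ come from regular functions on the first jet space of $V^r$. On
each standard chart of a projective embedding, they are polynomials over $\bK$ in the
affine coordinates and their derivatives. At each prime divisor of $Z$, use a chart in
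which the coordinates of $P$ are regular.

(b) Fix $\sigma$. Suppose that, for every $i$, the $\partial_i$-jets of the points of
$S$ lie on the curve given by a splitting. Then the Kodaira--Spencer map of each
pointed curve vanishes, contrary to (\ref{ht}). So the coordinates, and hence their
derivatives, are algebraic over the differential field generated by $U$. Now use
Lemma 4.

(c) Write $U'=U^{\sigma,i}$, evaluated at one factor. We claim that, for every
valuation trivial on $\widetilde\bK$, of any rank,
\begin{equation}\label{grow}
|U'|^{j+1}\le|U'\cup\partial U'|^j .
\end{equation}
Let $z$ be an \'etale coordinate on $C^\sigma$ at the center of the valuation, and put
$\zeta=\partial z$. The elements of $U'$ are polynomials $s_a\zeta^j+\cdots$ with
regular coefficients. If $|\zeta|\le1$, then $|U'|=1$ and the claim is clear. Otherwise
$|U'|=|\zeta|^j$, and the derivatives of these elements are
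$$(ds_a/dz)\,\zeta^{j+1}+js_a\,\zeta^{j-1}\partial\zeta$$
up to terms smaller than $\max(|\zeta|^{j+1},|\zeta|^{j-1}|\partial\zeta|)$. As
$\omega^j$ is very ample, the vectors $(s_a)$ and $(ds_a/dz)$ are independent in the
residue field. So $|\partial U'|\ge|\zeta|^{j+1}$, which proves the claim. By the
valuative criterion for integral dependence, (\ref{grow}) also holds for multiplicative
seminorms, trivial on $\widetilde\bK$, on the differential $\widetilde\bK$-algebra
generated by $U$.

If (c) fails for some $R$, then for each $J\ge J_0$ there is an absolute value with
$|U_{J_0}|=2$ and $|U_J|\le2^R$. Their limit along an ultrafilter is a multiplicative
seminorm $|\cdot|$ on that algebra, for which
$\|f\|=\sup_\gamma|\partial^\gamma f|$ is always finite. Now $\|f\|$ is the Gauss norm
of the Taylor series of $f$, so it is multiplicative. Moreover
$\|\partial f\|\le\|f\|$. Then (\ref{grow}) gives $\|U\|\le1$, contradicting
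$|U_{J_0}|=2$. \qed

\head{Notation:} Fix a small rational $\eps>0$. The constants implied by $O(\eps)$
depend only on the objects introduced so far. Shrink $T$, keeping it dense, so that
$|a_i(P)-a_i|<\eps$ for fixed rational numbers $a_i\ge0$. Fix integers
$\lambda>\deg\Theta+1$ and $R_0\ge\lambda/\eps$.

In the bundle of principal parts of order $J$ of $\cO_Z(\Theta)^{\oplus U}$, let $\cP$
be the subbundle generically spanned by the monomials in the increments of the $t_i$.
By (\ref{taut}), $\mu_{\max}(\cP|_B)<\lambda$. By Lemma 6(a), the $J$-jets of the
$u(P)$ form a regular section of $\cP$, with coordinates $\partial^\gamma u(P)$.
Together with the flag at $P$, this gives a section
$$y_P:Z\to\cP\times\Fl\subset\Pi:=\PP(\cO\oplus\cP)\times\Fl .$$
Here $\PP$ denotes the bundle of lines. Let $\xi$ be its hyperplane at infinity, which
$y_P$ does not meet, and put $\cL=(\xi+\lambda\Phi)/R_0$.

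Let $Y$ be the Zariski closure of the points $y_P$ in the generic fiber. For
$J\ge J_0$ it is a geometrically integral $\bK$-variety of dimension $m$. By
Lemma 6(b) and (c), we can fix $J$ so that all the classes $\eps\cL-M_i$ are big on
$Y$. Fix a finite map $Y\to\PP^m$, and let $\cO_Y(1)$ be the pullback of $\cO(1)$. We
may assume that this map is \'etale at the $y_P$.

We shall choose, in this order, a finite set $T_0\subset T$, an index $\nu$, a general
curve $B\subset Z_\nu$, and a large prime $\ell$. Let $\cY\subset\Pi|_B$ be the variety
of dimension $m+1$ defined by $Y$; we still write $Y$ for its generic fiber over $B$. On
$\cY$ the class $\cL$ is nef, the classes $\cL+M_i$ are ample, and
\begin{equation}\label{num}
\cL\cdot y_P\le\eps,\qquad\cL^{m-j}M_i^j\Phi\le\eps^jv,\quad
\mbox{where }v=\cL^m\Phi>0 .
\end{equation}
To {\em reduce modulo $\ell$} means to spread these data over a smooth finitely
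generated $\mathbb Z$-algebra, and to specialize at a general closed point of
characteristic $\ell$. Such a point lifts to the Witt vectors of length $2$. Let $I_P$
be the ideal of $y_P$ in $\cY$.

\begin{lem}
The following statements hold in characteristic $0$, and also after reduction modulo
$\ell$.

{\rm(a)} There is $c_4>0$, independent of $T_0,\nu,B,\ell$, with this property. If
$\cT$ is a line bundle on $\cY$, $j\le\ell$ and $\cT\cdot y_P+c_4j<0$, then every
section of $\cT/I_P^j\cT$, taken modulo torsion over $B$, is zero.

{\rm(b)} Given an integer $c_5$ and $\eta>0$, one can choose $T_0$ so that, for large
$\ell$, no nonzero section of $\cO_Y(c_5\ell)$ vanishes to order $\ge\eta\ell$ at all
$y_P$, $P\in T_0$.
\end{lem}
\pf (a) Choose over $\bK$ vector fields $\theta_1,\dots,\theta_m$ on the generic fiber
of $\cP\times\Fl$, with values in a multiple $aM_0$, which are tangent to $Y$ and
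independent at its generic point. We may assume that they are independent at the $y_P$.
Our rational basis of $\cP$ has poles of bounded degree. So does the dual basis, since
$\deg\cP$ is bounded above. Hence the poles of the $\theta_i$ on $\cP\times\Fl$ are
bounded by a divisor $\Gamma\subset Z$ of bounded degree.

Suppose that a section vanishes on $Y$ to exact order $j'<j$ at $y_P$. Then a suitable
product of $j'$ of the $\theta_i$ turns it into a nonzero section of
$y_P^*(\cT+j'aM_0)+j'\Gamma$ on $B$. So any $c_4>a(a_0+\eps)+\deg\Gamma$ will do.

(b) The norm of such a section is a form on $\PP^m$ of degree $O(\ell)$, with
multiplicity $\ge\eta\ell$ at the images of the $y_P$. As $T$ is dense, we can choose
$T_0$ so that these images lie on no hypersurface of degree less than any given number.
This is an open condition, so it survives the specializations. Now apply ($*$). \qed

We apply (b) finitely many times. In each case $c_5$ and $\eta$ are determined by the
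data over $\bK$, so one set $T_0$ serves throughout. The first application is the
variational argument used in equidistribution theorems, as in \cite{yuan}.

\begin{lem}
We have $\cL^mM_i\ge(a_i-O(\eps))v$ for all $i$.
\end{lem}
\pf Put $t=a_i-3\eps$; we may assume $t>0$. The class $\cL+t\Phi-M_i$ has degree
$\le-\eps$ on each $y_P$. By Lemma 7(a), the sections of its multiples vanish at the
$y_P$ to an order proportional to the multiple. By Lemma 7(b), in which $\ell$ can be
any large integer in characteristic $0$, the class is not big. Siu's inequality and
(\ref{num}) now give
$$(m+1)tv\le(\cL+t\Phi)^{m+1}\le(m+1)(\cL+t\Phi)^mM_i\le(m+1)(\cL^mM_i+mt\eps v),$$
and the lemma follows. \qed

Now reduce modulo $\ell$. Put $t=a_0+3\eps$, choose an integer $b'>0$ such that
$b'(\cL-t\Phi)$ is the class of a line bundle, and set
$$\cT=\lfloor\ell/b'\rfloor\,b'(\cL-t\Phi)+\ell M_0,\qquad\mbox{so that}\quad
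\cT\cdot y_P\le-\eps\ell+O(1).$$
Let $f:\cY\to W$ and $\pi:\cY\to B$ be the projections. Let $\cH\subset f^*\cE_W$ be
the inverse image of $\Fr^*\cN$. It is stable under the connection.

The map $Z\to W_0$ sends the pullback of $\cE_{W_0}$ to $\cE_Z$. The kernel of this
map, at the generic point of $B$, pulls back to a horizontal subbundle
$\cH'\subset\cH|_Y$ which projects isomorphically onto $\Fr^*\cN'$. Here we use that
$Y$ maps to a smooth fiber of $W\to W_0$. Let $\mathcal Q$ be the quotient of
$\pi_*(\cH\otimes\cT)$ by the subsheaf of sections that lie in $\cH'\otimes\cT$ on $Y$.
It is a vector bundle on $B$.

\begin{lem}
If $\eps$ is small enough and $\ell$ is large, then $H^0(B,\mathcal Q)\ne0$.
\end{lem}
\pf The flag filters $\cH\otimes\cT$, with quotients $\cT_0=\cT$ and
$\cT_i=\cT+\ell N_i$ for $1\le i\le\rho$. The class of $\cT_i$ differs from
$\ell(\cL+M_i-t\Phi)$ by one of finitely many classes. By Serre's vanishing theorem,
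applied before specialization, the $\cT_i$ have no higher direct images. So
$\mathcal Q$ has a filtration whose quotients are the $\pi_*\cT_i$ for
$\rho'<i\le\rho$, together with one bundle which contains $\pi_*\cT_0$ and has the same
rank. By (\ref{num}) and Lemmas 8 and 5,
\begin{align*}
\deg\mathcal Q&\ge\frac{\ell^{m+1}}{m!}\sum_{i\in I}
\Big(\frac{(\cL+M_i)^{m+1}}{m+1}-t\,(\cL+M_i)^m\Phi\Big)-O(\ell^m)\\
&\ge\frac{\ell^{m+1}v}{m!}\sum_{i\in I}(a_i-a_0-O(\eps))-O(\ell^m)
\ \ge\ \frac{\ell^{m+1}v}{2\,m!}.
\end{align*}
The rank of $\mathcal Q$ is $O(\ell^m)$, so Riemann--Roch gives a section. \qed

\head{End of the proof of Proposition 2:} Represent a nonzero section of $\mathcal Q$
by a section $s$ of $\cH\otimes\cT$ on $Y$. It does not lie in $\cH'\otimes\cT$.

On the subscheme defined by $I_P^\ell$, the maps $f$ and $q_P\pi$ agree modulo $I_P$.
Taylor's formula for the connection, to order $<\ell$, therefore identifies $f^*\cE_W$
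with $\pi^*q_P^*\cE_W$ on this subscheme. Compose with $q_P^*\cE_W\to\cE_Z$. The
Frobenius of the subscheme factors through $y_P$, so $\Fr^*\cN$ becomes
$\pi^*\Fr^*\cN_P$, which maps to zero in $\pi^*\Fr^*\Omega_Z$. We thus get a linear form
$$r_P:\cH/I_P^\ell\cH\to\cO_\cY/I_P^\ell .$$
It satisfies $r_P(\mathbf 1)=1$ and $r_P(\cH')=0$. Modulo $I_P^{\ell-1}$ it commutes
with the derivations of $Y$ over the function field of $B$.

Our section of $\mathcal Q$ lifts to $\cH\otimes\cT$ locally over $B$, and $r_P$ kills
the ambiguity. By Lemma 7(a), $r_P(s)$ vanishes to order $\ge2\eta\ell$ at $y_P$, where
$\eta=\min(1,\eps/c_4)/4$.

Over the function field of $Y$, consider the span of $\cH'$, of $s$ and of the covariant
derivatives of $s$, after trivializing $\cT$ rationally. {\em This span contains
$\mathbf 1$.} Indeed, $Y$ dominates its fiber of $W\to W_0$, separably for large $\ell$.
So a separating transcendence basis $z_1,z_2,\dots$ of that fiber extends to one of $Y$.
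Write $s=\sum\alpha_iw(z_i)+s'$, with $s'$ in the span of the pullback of $\cE_{W_0}$. If
all the $\alpha_i$ vanish, then $s$ is a nonzero multiple of $\mathbf 1$ modulo $\cH'$.
Otherwise, take $\theta=\partial/\partial z_i$ with $\alpha_i\ne0$. Since
$\theta^\ell=0$, the operator $\nabla_\theta^\ell$ is linear, and (\ref{conn}) gives
$$\nabla_\theta^\ell s=-(\ell-1)!\,\alpha_i\mathbf 1=\alpha_i\mathbf 1 .$$

As $\cH$ has rank $\rho+1$, the span is generated by a horizontal basis of $\cH'$ and by
derivatives of $s$ of order $\le\rho$ along fixed twisted vector fields. Multiplying at
each step by a suitable section, we may regard all these vectors as global sections of
$\cH\otimes\cO_Y(c'\ell)$. Here $c'$ is fixed, and the bundles
$\cO_Y(j\ell)=\Fr^*\cO_Y(j)$ carry their canonical connections. The value of $r_P$ on each
of these vectors vanishes to order $\ge2\eta\ell-\rho\ge\eta\ell$ at $y_P$.

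Let $\varpi\ne0$ be the wedge product of a basis chosen among them. Then
$\mathbf 1\wedge\varpi=0$. Contracting with $r_P$ gives
$\varpi=\mathbf 1\wedge\iota_{r_P}\varpi$ modulo $I_P^\ell$. So $\varpi$ vanishes to order
$\ge\eta\ell$ at every $y_P$, $P\in T_0$.

The exterior powers of $\cH$ are filtered by $\ell$-th powers of finitely many fixed line
bundles. The leading component of $\varpi$ for this filtration therefore gives a nonzero
section of $\cO_Y(c_5\ell)$, with $c_5$ fixed, which has the same vanishing. This
contradicts Lemma 7(b), and proves Proposition 2. \qed

\head{Conclusion:} We first prove Theorem 2. Take $n\ge\max(n_0,2g+3)$, and a subvariety of
$X_{n,d}$ of dimension $p>0$ with function field $F$. Its generic point consists of
$n$-pointed curves over extensions of $F$ whose degrees add up to $d$. By the definition of
$X_{n,d}$, each of them satisfies the hypothesis of Proposition 2.

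The map $X_{n,d}\to(\Sym^d\overline M_{g,1})^n$ is quasi-finite. Let $Z_1$ be a smooth
projective model of $F$ on which it is a morphism. The pullback $A$ of the natural ample
class is semiample and big on $Z_1$. For every base with function field $F$,
Proposition 2 gives
\begin{equation}\label{fin}
0<\deg A\le ndc\,\delta .
\end{equation}
Since $\delta=0$ for $\PP^1$, the variety $X_{n,d}$ contains no rational curve. So $Z_1$ is
not uniruled, and $K_{Z_1}$ is pseudo-effective \cite{bdpp}.

For small rational $\eps>0$ and a general representative of $A$, the pair $(Z_1,\eps A)$ is
klt and $K_{Z_1}+\eps A$ is big. By \cite{bchm} the pair has a log canonical model $Z$, on
which $H=K_Z+\eps A_Z$ is ample, where $A_Z$ is the transform of $A$. On a common resolution,
$K_{Z_1}+\eps A-H$ is effective. If $K_{Z_1}$ is not big, then neither is $H-\eps A$, and
Siu's inequality gives
$$K_ZH^{p-1}\le H^p\le p\,\eps\,AH^{p-1}.$$
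For the base $(Z,H)$ and $\eps<1/(pndc)$, this contradicts (\ref{fin}). So $Z_1$ is of
general type.

\medskip
We now prove Theorem 1. Take $n$ such that Theorem 2 holds for all $X_{n,e}$ with $e\le d$.
Each set $X_{n,e}(K)$ is finite. Otherwise its Zariski closure would have a geometrically
integral component of positive dimension with dense $K$-points, and this component would be
of general type. Let $\Sigma$ consist of the points $[C^j,P^j_1]$ that occur in these
finitely many cycles.

Let $[L:K]\le d$ and $P\in C(L)$. For each pair of $K$-embeddings
$\sigma,\sigma':L\to\overline K$, record either that $(C^\sigma,P^\sigma)$ and
$(C^{\sigma'},P^{\sigma'})$ are not isomorphic, or one isomorphism between them. For a given
$C$ there are at most $(84g)^{d^2}$ possible records.

Suppose that distinct points $P_1,\dots,P_n$ have the same record. Then, for each $i$, two
conjugates of $[C,P_1,\dots,P_n]$ coincide exactly when the corresponding conjugates of
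$[C,P_i]$ do. So the sum of the distinct conjugates is a $K$-point of some $X_{n,e}$, and
$[C,P_1]\in\Sigma$. Hence Theorem 1 holds with $N(g,d)=(n-1)(84g)^{d^2}$. \qed

\head{Remark:} Theorem 1 remains conditional. Lang's conjecture is used only for the
finiteness of the sets $X_{n,e}(K)$, and the number $N(g,d)$ is defined without it. Because
of the passage to an ultraproduct, the proof gives no explicit value for this number.

\small
\renewcommand{\refname}{{\small\sc References}}
\end{document}
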